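# Exact logarithmic corrections for the Kardar–Parisi–Zhang equation with marginally correlated noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional Kardar–Parisi–Zhang (KPZ) equation with Gaussian noise whose spatial correlations decay as $|x|^{2\rho-1}$, at the value $\rho=\frac14$ where the renormalization group places the boundary between short-range and long-range scaling. We prove that pure power-law scaling fails at this boundary, and we determine what replaces it. For droplet growth at any fixed coupling, the height variance is bounded above and below by constant multiples of $t^{2/3}(\ln t)^{8/9}$. The associated directed polymer wanders a distance of order $t^{2/3}(\ln t)^{2/9}$, and height differences have variance of order $x(\ln x)^{2/3}$. The proof uses no perturbation expansion, integrability or explicit stationary measure. It rests on Ward identities for two polymers in the same environment, which imply that their distance obeys martingale inequalities.

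## 1 Introduction

The KPZ equation [1] is the standard continuum description of a growing interface. In one dimension, white noise leads to the roughness exponent $\chi=\frac12$ and the dynamic exponent $z=\frac32$. Noise with sufficiently slowly decaying correlations changes these values. For a noise spectrum $|q|^{-2\rho}$, Medina et al. [2] found at one-loop order that the change sets in at $\rho=\frac14$, beyond which $\chi=(1+2\rho)/3$ and $z=(5-2\rho)/3$.

Janssen, Täuber and Frey [3] extended these exponents and the stability boundary $\rho=\frac14$ to all orders of perturbation theory. Self-consistent [4] and nonperturbative [5] approximations support this picture. The derivation of the long-range exponents in [3] requires a finite, nonzero fixed point. On the boundary itself the long-range fixed point merges with the short-range one, and the asymptotic behavior is left open.

Much less has been proved. For white noise, the order $t^{2/3}$ of the variance was obtained in [6] with the help of the Brownian stationary measure. For decaying power-law correlations, Lacoin [7], following [8], gave bounds on the exponents. At $\rho=\frac14$ they place the wandering exponent between $\frac23$ and $\frac34$, and the variance above $t^{5/8-\epsilon}$. Exact exponents are known for fractional Brownian potentials, whose increments grow with distance [9]. There are also results in infinite transverse dimension [10] and in the smooth phase above two dimensions [11]. For non-integrable planar first-passage percolation, a variance bound $t^{1-\epsilon}$ is a recent achievement [12].

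Here we determine the fluctuations at $\rho=\frac14$ up to constant factors. This proves the exponents of [3] on the stability boundary and shows that they carry logarithmic corrections.

Several ingredients come from earlier work. The integration by parts behind (3.1) is that of Gu and Quastel [13]. Exchanging paths where they meet goes back to Karlin and McGregor [14]. The inequalities of Section 3.2 are of the type introduced by Newman and Wright [15] for demimartingales. The selection of regular scales follows Basu, Sidoravicius and Sly [16], and the use of tilt symmetry is classical [17]. To our knowledge, the new elements are the positivity statement of Lemma 1, the transfer estimate of Lemma 6, and the self-consistent argument built on them.

Section 2 defines the model and states the result. Section 3 expresses the height variance through the force between two polymers. Section 4 collects estimates for a single polymer. Section 5 bounds the force from both sides and completes the proof. We close with a summary, and one technical lemma is proved in the Appendix.

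## 2 The KPZ equation with marginally correlated noise

### 2.1 Model equations and directed polymers

We consider
$$\partial_th=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi,\qquad \mathbb E\,\xi(t,x)\xi(t',x')=\delta(t-t')R(x-x'),$$
with centered Gaussian noise and
$$R(x)=w_0(1-|x|)_++w(1+|x|)^{-1/2},\qquad w_0\ge0,\quad w>0. \tag{2.1}$$
This is the model of [3] for $d=1$ and $\rho=\frac14$, with a short-distance cutoff. General values of the surface tension and the nonlinearity can be absorbed in $w_0$ and $w$. Positive constants $c,C,\dots$ depend only on $w_0$ and $w$, and $\asymp$ denotes equality up to such constants.

Put $k=-R'$ and $k(0)=0$. Then $k$ is odd and bounded. On $(0,\infty)$ it is decreasing and $k(x)\asymp(1+x)^{-3/2}$. Writing $(1+|x|)^{-1/2}$ as a mixture of exponentials gives
$$\hat R(q)\ge c\,(|q|^{1/2}+q^2)^{-1}. \tag{2.2}$$

For a path $X$ on a time interval $J$ let $H(X)=\int_J\xi(t,X_t)\,dt$. With $E^{y,y'}$ the expectation for a Brownian bridge from $y$ to $y'$, define
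$$W_J(y,y')=\ln E^{y,y'}e^{H}.$$
The polymer measure $Q_J^{y,y'}$ has density $e^{H-W_J}$ with respect to the bridge. We write $W_T$ for $J=[0,T]$ and $W=W_T(0,0)$. The Cole–Hopf solution with droplet (narrow wedge) initial data is $h(T,x)=W_T(0,x)$ plus a deterministic function.

The symbols $\mathbb P,\mathbb E$ refer to the noise and the polymers jointly. Different polymers are sampled independently in the same noise. Suprema over endpoints are essential suprema. We use three elementary properties.

*Tilt symmetry.* For deterministic $f$, the noise $\xi(t,x+f(t))$ has the law of $\xi$. Thus $W_J(y,y')$ is stationary in $(y,y')$, and the law of a polymer relative to its chord does not depend on the endpoints. Let $W^f$ be $W$ computed in the shifted noise, and let $S_f(X)=\int\dot f\,dX$. If $f(0)=f(T)=0$, the Cameron–Martin formula gives
$$\ln Q\big(e^{S_f}\big)=W^f-W+\tfrac12\int\dot f^2 . \tag{2.3}$$

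*Markov property.* Given its positions at finitely many times, a polymer consists of independent polymers on the intervening intervals. These depend on independent parts of the noise.

*Exchange.* The joint law of two polymers is unchanged if they swap their pieces between the last meeting before a given time and the first meeting after it. Indeed, this preserves the law of two bridges and the sum of the two energies. The same holds for the pieces between the first and last meetings. The latter exchange yields a coupling in which polymers are monotone in their endpoints.

### 2.2 Scaling behavior

The answer can be guessed from the one-loop flow of [3]. At $d=1$, $\rho=\frac14$, the short-range and long-range couplings $u,v$ obey
$$\beta_u=-u+\tfrac12u^2+\tfrac58uv+O(v^2),\qquad \beta_v=v\left(-\tfrac32+\tfrac34u+\tfrac98v\right).$$
The flow approaches $(2,0)$ along $u\simeq2-\frac54v$, where $\beta_v\simeq\frac3{16}v^2$. Hence $v\simeq16/(3\ln x)$ at length $x$. The anomalous dimension $-v/8$ then produces a factor $(\ln x)^{2/3}$ in the height correlations. This calculation is heuristic and is not used below.

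**Theorem.** *For every $w_0\ge0$ and $w>0$, and all $T\ge2$,*
$$\operatorname{Var}h(T,0)\asymp T^{2/3}(\ln T)^{8/9},\qquad \big(\mathbb EX_{T/2}^2\big)^{1/2}\asymp T^{2/3}(\ln T)^{2/9},$$
*where $X$ is the polymer from $(0,0)$ to $(T,0)$. Moreover,*
$$\mathbb P\big(|h(T,0)-\mathbb Eh(T,0)|>KT^{1/3}(\ln T)^{4/9}\big)\le Ce^{-cK}.$$
*For large $T$ and $T^{1/2}\le x\le T^{2/3}$,*
$$\operatorname{Var}\,[h(T,x)-h(T,0)]\asymp x(\ln x)^{2/3}.$$

## 3 Ward identities for two polymers

### 3.1 The variance as an integrated force

Fix $T$ and $x>0$. Let $X,\tilde X$ be polymers from $(0,0)$ to $(T,0)$, and let $Y,\tilde Y$ be polymers from $(0,x)$ to $(T,0)$. Let $T_*$ be the first meeting time of $X$ and $Y$. Define
$$D_t=(Y_t-X_t)1_{\{t<T_*\}},\qquad \Gamma=\int_0^Tk(D_t)\,dt,\qquad G(r,r')=\mathbb E\int_0^T1_{\{r<D_t\le r'\}}\,dt .$$

Suppose for the moment that the noise is smoothed in space. The covariance of $\int f\,\partial_x\xi(t,X_t)\,dt$ with $H(Z)$, for fixed paths $X,Z$, is $\int f\,k(Z_t-X_t)\,dt$.

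Now $\partial_xW_T(x,0)$ is the polymer average of $\int(1-t/T)\,\partial_x\xi(t,Y_t)\,dt$. Gaussian integration by parts gives
$$\mathbb E[W\,\partial_xW_T(x,0)]=-\int_0^T(1-t/T)\,\mathbb E\,k(Y_t-X_t)\,dt,$$
because the terms containing $k(0)$ and $k(\tilde Y_t-Y_t)$ vanish by antisymmetry. By exchange, the event $T_*<t$ does not contribute. Therefore
$$\operatorname{Var}[W_T(x,0)-W]=2\int_0^xA(x')\,dx',\qquad A(x)=\mathbb E\int_0^T(1-t/T)\,k(D_t)\,dt . \tag{3.1}$$

Next let $f\ge0$ be piecewise linear with $f(0)=f(T)=0$. For a bounded measurable functional $\Psi(X,Y)$, put $\partial^X\Psi=\frac{d}{d\epsilon}\mathbb E\Psi(X+\epsilon f,Y)|_{\epsilon=0}$, and define $\partial^Y\Psi$ likewise. Integrating by parts first in the bridge and then in the noise, we find
$$\mathbb E[\Psi S_f(X)]=\partial^X\Psi+\int f(t)\,\mathbb E\Big[\Psi\Big\{k(Y_t-X_t)-\sum_{Z=\tilde X,\tilde Y}k(Z_t-X_t)\Big\}\Big]dt. \tag{3.2}$$
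Let $\Phi$ be a bounded functional of $D$. By exchange, $\mathbb E[\Phi\,(Y_t-X_t)]=\mathbb E[\Phi D_t]$. Subtracting (3.2) from its counterpart for $Y$ gives
$$\mathbb E[\Phi S_f(D)]=\partial^Y\Phi-\partial^X\Phi+\sum_{Z=\tilde X,\tilde Y}\int f(t)\,\mathbb E[\Phi\,c_t]\,dt, \tag{3.3}$$
where
$$c_t=k(Z_t-X_t)+k(Y_t-Z_t)+k(X_t-Y_t).$$

These identities survive the removal of the smoothing. To see this, write them in integrated form in $x$ or $\epsilon$. The smoothed kernels are odd, uniformly bounded and converge almost everywhere, and the polymer densities converge in every $L^p$. The limiting integrands are continuous in the parameter.

### 3.2 Positivity and martingale inequalities

We call $\Phi$ increasing if it is nondecreasing for the pointwise order on paths.

**Lemma 1.** *If $\Phi$ is bounded and increasing, then $t\mapsto\mathbb E[\Phi D_t]$ is concave.*

*Proof.* We show that the right side of (3.3) is nonnegative. Clearly $\partial^Y\Phi\ge0\ge\partial^X\Phi$.

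Fix $t$ and $Z$. Consider the last time before $t$ at which two of the paths $X,Y,Z$ coincide. Such a time exists because $Z$ starts together with $X$ or $Y$, and triple contacts have probability zero. Exchange these two paths from that time until their next meeting. This is a measure-preserving involution, which we denote by $\dagger$. It reverses the sign of $c_t$ and preserves the event $\{T_*>t\}$.

If $T_*\le t$, then $D^\dagger=D$, so this event contributes zero. If $T_*>t$, the exchange involves $Z$. Exactly one of the two paired configurations then lies in
$$O_t=\{T_*>t,\ X_t<Z_t<Y_t\}.$$
Hence
$$\mathbb E[\Phi\,c_t]=\mathbb E\big[(\Phi-\Phi^\dagger)\,c_t;\ O_t\big]. \tag{3.4}$$
On $O_t$ the exchange either moves $X$ pointwise to the right or moves $Y$ pointwise to the left. Thus $D^\dagger\le D$ and $\Phi^\dagger\le\Phi$. Since $k$ decreases on $(0,\infty)$,
$$c_t\ge k(Z_t-X_t)\ge0\quad\text{on }O_t. \tag{3.5}$$
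So $\mathbb E[\Phi S_f(D)]\ge0$ for every tent function $f$, which is the claimed concavity. ∎

If $\Theta\ge0$ is bounded and decreasing, then $\mathbb E[\Theta D_t]$ is convex, nonnegative and zero at $T$. Consequently
$$\mathbb E[\Theta\,(D_{t'}-D_t)]\le0\qquad(t<t'). \tag{3.6}$$
We apply this along a deterministic partition $(t_j)$ in three ways.

First take $\Theta=e_j:=(r-D_{t_j})_+$. Then $\mathbb E\,e_j(e_j-e_{j+1})\le0$, so $\mathbb E(e_{j+1}-e_j)^2\le\mathbb E(e_{j+1}^2-e_j^2)$. Summing gives
$$\mathbb E\sum_j(D_{t_{j+1}}\wedge r-D_{t_j}\wedge r)^2\le r^2,\qquad G(0,r)\le r^2. \tag{3.7}$$
The second bound follows by refining the partition, since $D$ has quadratic variation $2t$ before $T_*$.

Second, for $0<r<r'$, let $\Theta_j$ indicate that the most recent visit of $(D_{t_i})_{i\le j}$ to $[0,r]\cup[r',\infty)$ was to $[0,r]$. This functional is decreasing. With $U$ the number of upcrossings, $\sum_j\Theta_j(D_{t_{j+1}}-D_{t_j})\ge(r'-r)U-r$. Hence
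$$\mathbb E\,\#\{\text{crossings of }[r,r']\text{ by }D\}\le1+\frac{2r}{r'-r}. \tag{3.8}$$

Third, take $\Theta_j=1\{\max_{i\le j}D_{t_i}\le r\}$. This gives
$$\mathbb P(\max D>r)\le x/r. \tag{3.9}$$

Thus the pair passes through each dyadic range of distances only a bounded number of times on average. The remaining task is to determine how long each passage lasts.

## 4 Fluctuations of a single polymer

### 4.1 The fluctuation scale

Let $\mu_s=\mathbb EW_s(0,0)$ and define
$$\Omega_s(u)=\sup_{|y|,|y'|\le\sqrt{us}}|W_s(y,y')-\mu_s|,\qquad \sigma(s)=\inf\{u\ge1:\ \mathbb E\,e^{\Omega_s(u)/u}\le e\}.$$
The field $W_s$ is $\frac12$-Hölder in every $L^p$, and it is a $\sqrt{sR(0)}$-Lipschitz function of the noise. Kolmogorov's criterion and Gaussian concentration therefore show that $\sigma$ is bounded on bounded intervals.

Covering a larger box by smaller ones gives, for all $u\ge\sigma(s)$,
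$$\mathbb P(\Omega_s(u)>Ku)\le Ce^{-K/2}. \tag{4.1}$$
In particular $\operatorname{Var}W\le C\sigma(T)^2$.

By (2.3) and Chebyshev's inequality, $Q(X_t>y)\le\exp(W^f-W-2y^2/T)$ for a suitable tent $f$. Combine this with (4.1) and monotonicity. If $|J|=s$, $t\in J$, $u\ge\sigma(s)$, and $y,y'$ range over given intervals of length $\sqrt{us}$, we obtain
$$\mathbb E\sup_{y,y'}Q_J^{y,y'}\big(|X_t-\mathrm{chord}(t)|>K\sqrt{us}\big)\le Ce^{-cK^2}. \tag{4.2}$$

Projection on the first Wiener chaos gives $\operatorname{Var}W\ge\int_0^T\mathbb ER(X_t-X_t')\,dt$, where $X'$ is a polymer in an independent noise. By (4.2), for $T\ge1$,
$$\operatorname{Var}W\ge cT\,(T\sigma(T))^{-1/4},\qquad\text{and hence}\qquad\sigma(T)\ge cT^{1/3}. \tag{4.3}$$

Fix $\eta=1/700$. Call $T\ge1$ *regular* if $\sigma(s)\le2\sigma(T)(s/T)^\eta$ for $1\le s\le T$. A point that maximizes $\sigma(s)s^{-\eta}$ over an interval $[1,T']$, to within a factor 2, is regular. The next lemma, proved in the Appendix, says that $\sigma$ describes typical fluctuations at regular times.

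**Lemma 2.** *There are constants $T_0,K_0,c_0$ with the following properties. Let $T$ be regular and $L=\sqrt{T\sigma(T)}$.*

*(a) If $T\ge T_0$ and $f(t)\ge K_0L\min(t,T-t)/T$, then $\mathbb E(W^f-W)^2\ge c\,\sigma(T)^2$.*

*(b) $\mathbb P(|X_{T/2}|>c_0L)\ge c_0$.*

*The same holds, with other constants, if the factor 2 in the definition of regularity is replaced by any fixed number.*

### 4.2 Trial bounds and uniform estimates

Let $\Lambda$ be a large parameter. For $s\ge1$ put
$$\bar\sigma(s)=\Lambda s^{1/3}(1+\ln s)^{4/9},$$
and put $\bar\sigma(s)=\Lambda$ for $s<1$. Let $\bar L(s)=\sqrt{s\bar\sigma(s)}$ and $n=1+\ln T$. For $s\ge1$,
$$2^{2/3}\le\bar L(2s)/\bar L(s)\le2^{8/9}. \tag{4.4}$$
Until Section 5.4 we take $T\ge1$ and assume the trial bounds
$$\text{(U)}\quad\sigma(s)\le\bar\sigma(s)\ \ (s\le T),\qquad\qquad\text{(L)}\quad\sigma(s)\ge\Lambda^{-2}\bar\sigma(s)\ \ (1\le s\le T/2).$$
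We will show that they reproduce themselves with better powers of $\Lambda$. It is therefore essential that **no constant below depends on $\Lambda$**.

**Lemma 3.** *(a) If $u\ge\sup_{s\le T}\sigma(s)$, then $\mathbb P(\max|X|>K\sqrt{uT})\le Ce^{-cK^2}$. This does not use the trial bounds.*

*(b) With probability at least $1-e^{-20n}$, we have $|X_t-X_{t'}|\le C\sqrt n\,\bar L(|t-t'|\vee1)$ for all $t,t'$.*

*Proof.* Consider a dyadic subinterval of length $s=2^{-j}T$. Set $u_j=u$ in case (a) and $u_j=\bar\sigma(s)$ in case (b), so that $u_0/u_j\le C2^j$.

By (4.2), both ends of this piece of the polymer lie within $K'\sqrt{u_0T}$ of the origin, except with probability $Ce^{-cK'^2}$. Cover this range by cells of length $\sqrt{u_js}$ and apply (4.2) to each pair of cells. The midpoint then deviates from the chord by more than $K'\sqrt{u_js}$ with probability at most $C4^je^{-cK'^2}$.

Take $K'=K+C\sqrt j$ and sum over all dyadic intervals. Outside an event of probability $Ce^{-cK^2}$, the expansion of $X$ in dyadic tent functions gives
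$$|X_t-X_{t'}|\le C\sum_j(K+\sqrt j)\sqrt{u_j2^{-j}T}\,\min\big(1,2^j|t-t'|/T\big).$$
This proves (a). Taking $K=C\sqrt n$ and using (4.4) proves (b). ∎

The factor $\sqrt n$ can be avoided on average. A *chain* is a sequence of consecutive intervals $J_1,\dots,J_N\subset[0,T]$ with integer endpoints. Their lengths are powers of 2, and neighboring lengths differ by at most a factor 2. For $i<N$, let $K_i\bar L(|J_i|)$ be the distance of $X$ from its chord over $J_i\cup J_{i+1}$, measured at the common endpoint.

**Lemma 4.** *For each possible interval $J$, let $V_J\ge0$ be a functional of the path on $J$. Suppose that $\mathbb E\sup_{y,y'}Q_J^{y,y'}(e^{V_J})\le2$ whenever $y,y'$ range over given intervals of length $\bar L(|J|)$. Then, with probability at least $1-e^{-5n}$, every chain satisfies*
$$\sum_iV_{J_i}+\sum_iK_i\le C(N+n).$$

*Proof.* Fix a chain. At each of its $N+1$ endpoints, cut space into cells whose length is the smaller adjacent value of $\bar L(|J_i|)$. Let $\mathbf y$ specify one cell at each endpoint, and let $p(\mathbf y)$ be the probability that $X$ visits all these cells. On this event $K_i=\kappa_i(\mathbf y)+O(1)$, where $\kappa_i$ is computed from the cell centers.

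The Markov property and (4.2) bound $p(\mathbf y)$ by $\prod Ce^{-c\kappa_i^2}$, with the product taken over even $i$, or over odd $i$. Also $p(\mathbf y)\le p_0:=C\exp[-c(y_0^2+y_1^2)/\bar L(T)^2]$, where $y_0,y_1$ are the first two centers. We use the geometric mean of these three bounds.

The expectation of $e^{\sum V_{J_i}}$ on the event specified by $\mathbf y$ is at most $2^N$. By Cauchy–Schwarz,
$$\mathbb E\,e^{\frac12\sum V_{J_i}+\sum K_i}\le C^N\sum_{\mathbf y}p_0^{1/6}\prod_ie^{\kappa_i-c\kappa_i^2}\le C^NT^2 .$$
In the last step we summed over the cells from last to first. Each cell beyond the second contributes a bounded factor. There are at most $CT^23^N$ chains of $N$ intervals, so Chebyshev's inequality and a union bound finish the proof. ∎

### 4.3 Straight stretches are rare

Given $\tau$, write
$$S_t=X_{t+\tau/2}-\tfrac12(X_t+X_{t+\tau}).$$
Given also $a$ and $m$, call an interval $J$ of length $\theta$ *straight* if
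$$\big|\{t:\ [t,t+\tau]\subset J,\ |S_t|\ge a\}\big|<\theta/(8m).$$

**Lemma 5.** *There is a constant $C_1$ such that the following holds. Let $b\ge\Lambda$, $m=\lceil C_1\ln b\rceil$ and $2m\le\theta\le T$. Then one can choose $\tau\in[1,\theta/2m]$ and $a\le\bar L(\tau)$ with*
$$a^2/\tau\ge c\,m^{-4}\Lambda^{-2.01}\,\bar\sigma(\theta/2m), \tag{4.5}$$
*such that $\mathbb E\sup_{y,y'}Q^{y,y'}_J(J\text{ is straight})\le b^{-10}$ when $y,y'$ range over given intervals of length $\bar L(\theta)$.*

*Proof.* Let $\theta'=\theta/2m$. Choose $\tau$ to maximize $\sigma(s)s^{-\eta}$ on $[1,\theta']$ to within a factor 2. Then $\tau$ is regular, and (U), (L) give
$$\tfrac12\Lambda^{-2}\bar\sigma(\theta')(\tau/\theta')^\eta\le\sigma(\tau)\le\bar\sigma(\theta')(\tau/\theta')^{1/3}.$$
Hence $\theta'/\tau\le\Lambda^7$ and $\sigma(\tau)\ge\frac12\Lambda^{-2.01}\bar\sigma(\theta')$. Put $L=\sqrt{\tau\sigma(\tau)}$, $r=c_0L/4$ and $a=r/(2m^2)$. Then (4.5) holds, and $\bar L(\theta)/L\le Cm\Lambda^9$.

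By tilt symmetry we may center both endpoint intervals at zero. For $t$ in the first half of $J$, let $F_t$ be the event that $|S_{t+i\tau/2}|<a$ for $0\le i\le2m-2$. If $J$ is straight, $F_t$ holds for at least half of these $t$.

On $F_t$, the $2m+1$ points $X_{t+i\tau/2}$ are within $m^2a=r/2$ of their chord. They are therefore within $r$ of a line whose two end values lie in $(r/2)\mathbb Z$. By Lemma 3(a) and monotonicity, we may restrict attention to $C(m\bar L(\theta)/L)^2$ such lines, at a cost $Ce^{-cm^2}$.

Fix a line and one of the $m$ disjoint slabs of length $\tau$, and measure positions from the line. By monotonicity,
$$\sup_{|y|,|y'|\le r}Q^{y,y'}(|X_{\rm mid}|\le r)\le Q^{-r,-r}(X_{\rm mid}\le r)-Q^{r,r}(X_{\rm mid}<-r).$$
The right side has expectation $\mathbb E\,Q^{0,0}(|X_{\rm mid}|\le2r)\le1-c_0$, by Lemma 2(b). The slabs are independent, so
$$\mathbb E\sup Q(F_t)\le Ce^{-cm^2}+Cm^4\Lambda^{18}(1-c_0)^m\le\tfrac12b^{-10}$$
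if $C_1$ is large. Averaging over $t$ proves the claim. ∎

From now on, straightness refers to these choices of $\tau,a,m$. They depend only on $\theta$ and $b$.

## 5 Coalescence and the logarithmic correction

### 5.1 From the bending of one polymer to the motion of the pair

The next lemma shows that $X$ cannot bend many times while $Y$ stays at a distance of order $\ell$. The only exception is the direct effect of the long-wavelength noise, which moves both polymers together.

**Lemma 6.** *Let $\ell\ge16$, $1\le\tau\le T$, $\bar L(\tau)\le\ell$ and $0<a\le\ell$. Let $\mathcal B$ be the set of $t$ such that $|S_t|\ge a$ and $\ell\le D\le6\ell$ on $[t,t+\tau]$. Then*
$$\mathbb E|\mathcal B|\le C\frac{\tau\ell^2}{a^2}+C\frac{\sqrt n\,\tau^{3/2}\ell^{-5/4}}{a}\,G(\ell/2,12\ell).$$

*Proof. Step 1: test functionals.* Fix $I=[t,t+\tau]$ and write $D_i=D_{t+i\tau/2}$ for $i=0,1,2$. Let $f$ be the tent on $I$ with slopes $\pm\frac12$, so that $S_f(X)=S_t$. We use the following continuous piecewise linear functions:

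- $\phi(z)=\max(-1,\min(z,1))$;
- $\psi$, equal to 1 on $[\ell,6\ell]$ and to 0 outside $(\ell/2,12\ell)$;
- $\omega(d)=(13-d/\ell)_+$;
- $\omega_0$, equal to 1 on $[0,\ell/3]$ and to 0 on $[\ell/2,\infty)$.

Define
$$\Psi=\phi(S_t/a)\,1_{\{\min_ID>\ell/4\}}\prod_i\psi(D_i),$$
$$\Theta=\Big[C_2\frac\ell a+\max\big(1_{\{\min_ID\le\ell/4\}},\,\omega_0(D_0)\big)\Big]\prod_i\omega(D_i).$$
The functional $\Theta$ is decreasing.

Suppose one of the paths $X,Y$ is moved pointwise away from the other, and denote the new values by primes. We claim that, for $C_2$ large,
$$|\Psi'-\Psi|\le\Theta-\Theta'. \tag{5.1}$$
We may assume that $\Psi$ or $\Psi'$ is nonzero, so that all $\omega(D_i)\ge1$.

If $\min_ID>\ell/4$, put $\delta=\max_i(D_i'-D_i)$. Then $|\Psi'-\Psi|\le C\min(1,\delta/a)$, while $\prod\omega$ drops by at least $\min(1,\delta/\ell)$. If $\min_ID\le\ell/4$, then $\Psi=0$ and $\Psi'\ne0$, and the maximum in $\Theta$ drops from 1 to 0. This proves (5.1).

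*Step 2: the short-range force.* Split $k=k_1+k_2$ with a smooth even cutoff on the scale $\ell$. Here $k_1=k$ for $|y|\le\ell/16$, $k_1=0$ for $|y|\ge\ell/8$, and $0\le k_1\le k$ on $(0,\infty)$. For $s\in I$, the involution of Lemma 1 gives
$$\mathbb E[\Psi\,k_1(Z_s-X_s)]=\mathbb E\big[(\Psi-\Psi^\dagger)\,k_1(Z_s-X_s);\ O_s\big].$$
When $Z$ is exchanged with $X$, this follows from the oddness of $k_1$. When $Z$ is exchanged with $Y$, the paired configuration contributes $\Psi^\dagger k_1(Y_s-X_s)$. But $\Psi^\dagger\neq0$ forces $Y_s-X_s>Z_s-X_s>\ell/4$. So this term and $\Psi^\dagger k_1(Z_s-X_s)$ both vanish.

By (5.1), (3.4) and (3.5), it follows that $|\mathbb E[\Psi k_1(Z_s-X_s)]|\le-\mathbb E[\Theta c_s]$. Also $\Psi k_1(Y_s-X_s)=0$, and (5.1) gives $|\partial^X\Psi|\le\partial^X\Theta$. Comparing (3.2) with (3.3) for $\Phi=-\Theta$, we obtain
$$\mathbb E[\Psi S_t]\le-\mathbb E[\Theta S_f(D)]+F, \tag{5.2}$$
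where $F$ is the integral in (3.2) with $k$ replaced by $k_2$.

*Step 3: the long-range force.* Let $\bar X_s=X_{t+\lfloor s-t\rfloor}$. For a deterministic step path $z$, let $\Xi(z)$ be the linear functional of the noise whose covariance with $\xi(s,y)$ is $f(s)k_2(y-z_s)$. By (2.2) it exists, and with $\Xi_0=\tau^{3/2}\ell^{-5/4}$,
$$\|\Xi(z)\|_2\le C\Xi_0,\qquad\|\Xi(z)-\Xi(z')\|_2\le C\Xi_0\,\|z-z'\|_\infty/\ell .$$
Gaussian integration by parts and $k_2(0)=0$ give
$$\big|F-\mathbb E[\Psi\,\Xi(\bar X)]\big|\le C\tau^2\,\mathbb E\big[|\Psi|\min(1,\ell^{-5/2}\|X-\bar X\|_\infty)\big].$$
On the event of Lemma 3(b), $\|X-\bar X\|_\infty\le C\sqrt n\,\ell\tau^{-2/3}$. The error there is at most $C\sqrt n\,\Xi_0|\Psi|$.

On the same event, the grid values of $X/\ell$ are bounded by $C\sqrt n\,T$. As a function of $s/\tau$ they are $\frac23$-Hölder with constant $C\sqrt n$. This deterministic class of paths has metric entropy at most $Cn\epsilon^{-3/2}$ in the supremum norm, for $\epsilon\le1$.

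Dudley's bound controls the mean supremum of a Gaussian process by the integral of the square root of its entropy. Gaussian concentration controls the deviations from that mean [18]. Together they show that $\sup|\Xi|\le C\sqrt n\,\Xi_0$ over this class, with probability at least $1-e^{-20n}$.

It remains to treat the exceptional events. The relative entropy of the joint law of $(\xi,X)$ with respect to the product of noise and bridge is at most $TR(0)$. The entropy inequality therefore gives $\mathbb E\,\Xi(\bar X)^2\le CT^4$. By Cauchy–Schwarz,
$$|F|\le C\sqrt n\,\Xi_0\,\mathbb P(\ell/2<D_t\le12\ell)+CT^{-2}. \tag{5.3}$$

*Step 4: summation.* Let $t$ run through a grid $t_j$ of spacing $\tau/2$. Put $d_j=D_{t_j}\wedge13\ell$ and $\Delta_j=d_{j+1}-d_j$. Where $\Theta_j\ne0$, we have $S_f(D)=\frac12(\Delta_j-\Delta_{j+1})$.

The function $\varphi=(C_2\ell/a+\omega_0)\omega^3$ is bounded by $C\ell/a$ and has Lipschitz constant $C/a$. Moreover,
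$$|\Theta_j-\varphi(d_j)|\le\frac Ca(|\Delta_j|+|\Delta_{j+1}|)+C\,1\{D\text{ crosses }[\ell/4,\ell/3]\text{ in }I_j\}.$$
Summation by parts gives $|\sum_j\varphi(d_j)(\Delta_j-\Delta_{j+1})|\le\frac Ca(\ell^2+\sum_j\Delta_j^2)$. By (3.7) and (3.8),
$$\Big|\sum_j\mathbb E[\Theta_jS_{f_j}(D)]\Big|\le C\ell^2/a .$$
Finally, $\Psi S_t\ge a1_{\{t\in\mathcal B\}}$. Sum (5.2) over the grid, use (5.3), and integrate over the offset of the grid. ∎

We now fix the parameters. Let $\ell\ge1$, let $\nu\ge1$ be within a factor 10 of $1+\ln\ell$, and let $b\ge\Lambda\max(1,n/\nu)$. With $m$ as in Lemma 5, put
$$\theta(\ell)=b^{-3/4}\nu^{-1/3}\ell^{3/2},\qquad g=\Lambda\,b^{0.27}\nu^{-1/3}. \tag{5.4}$$
An interval of length $\theta(\ell)$ is *clean* if $\ell\le D\le6\ell$ on it.

**Lemma 7.** *(a) Suppose $2m\le\theta(\ell)\le T$. Any random family of disjoint, clean, non-straight intervals of length $\theta(\ell)$ has expected total length at most*
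$$Cg\ell^{3/2}+Cb^{-1/10}G(\ell/2,12\ell).$$
*(b) If $\theta(\ell)\le100m$, then $\ell^{1/2}\le Cg$.*

*Proof.* (a) We have $\bar L(\theta)\le C\ell$. Since $\tau\le\theta/2m$ and $\Lambda$ is large, Lemma 6 applies. The total length is at most $8m|\mathcal B|$.

We have $1+\ln(\theta/2m)\ge c\nu/\ln b$, as one sees by treating $\nu\ge C\ln b$ and $\nu<C\ln b$ separately. Thus (4.5) gives
$$a^2/\tau\ge c\,m^{-5}\Lambda^{-1.01}b^{-1/4}\nu^{1/3}\ell^{1/2}.$$
It follows that $m\tau\ell^2/a^2\le Cg\ell^{3/2}$. Using $\tau\le\theta$, it also follows that
$$m^2n\tau^3\ell^{-5/2}a^{-2}\le Cm^7(n/\nu)\Lambda^{1.01}b^{-5/4}\le Cb^{-1/5}.$$

(b) The hypothesis forces $\nu\le C\ln b$. Hence $\ell^{1/2}\le Cm^{1/3}b^{1/4}\nu^{1/9}\le Cg$. ∎

### 5.2 Upper bound on the force

**Proposition 8.** *For every $x>0$, $\mathbb E\Gamma\le C\Lambda^{1.27}n^{2/3}$.*

*Proof.* Distances $D\le1$ contribute at most $C$, by (3.7). Distances $D\ge T^{2/3}$ contribute at most $Tk(T^{2/3})\le C$.

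Divide the remaining distances into bands $\nu\le1+\ln D\le2\nu$, where $\nu\le n$ runs through the powers of 2. In each band take $b=\Lambda n/\nu$, and write $\theta(d)=\varepsilon d^{3/2}$ as in (5.4). The part of the band with $\theta(D)\le100m$ contributes at most $Cg$, by (3.7) and Lemma 7(b). Call the rest of the band $[d_1,d_2]$.

Let $\mathcal E$ be the union of those components of $\{t:d_1/2\le D_t\le2d_2\}$ on which $D$ visits $[d_1,d_2]$. By (3.8), their number $p$ satisfies $\mathbb Ep\le C$. If $\mathcal E$ is nonempty, define
$$\vartheta(t)=\min_{t'\in\mathcal E}\big[\theta(D_{t'})+|t-t'|/10\big].$$
Starting from $t_0=0$, let $t_{i+1}-t_i$ be the power of 2 in $(\vartheta(t_i)/4,\vartheta(t_i)/2]$. The $N$ resulting intervals contained in $[0,T]$ form a chain, with lengths at least $2m$. On an interval of length $s$ we have $s\le\vartheta\le5s$. Therefore
$$\int_{\mathcal E}k(D_t)\,dt\le C\varepsilon\int_0^T\frac{dt}{\vartheta(t)}\le C\varepsilon(N+1). \tag{5.5}$$

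To count the intervals, consider one of length $s$ and define $\ell$ by $s=\theta(\ell)$. Within $40s$ of its left end there is a time in $\mathcal E$ at which $D<3\ell$. There are three cases.

1. An endpoint of $\mathcal E$ lies within $41s$ of the left end. There are $O(n)$ possible lengths, so at most $Cnp$ intervals are of this kind. In the other two cases the whole neighborhood lies in $\mathcal E$, and $D\ge\ell$ on the interval.
2. $D$ exceeds $6\ell$ somewhere on the interval. Then $D$ crosses $[3\ell,6\ell]$ within that neighborhood. By (3.8), the expected number of such intervals is at most $C$ for each length, and at most $Cn$ in all.
3. The interval is clean. At most $C\nu$ different lengths occur in this case.

Apply Lemma 4 with $V_J=(\ln b)\,1\{J\text{ straight}\}$ for $|J|\ge2m$, and $V_J=0$ otherwise. This is allowed by Lemma 5. Outside an event of probability $e^{-5n}$, the number of straight intervals is at most $C(N+n)/\ln b\le(N+n)/2$. On the exceptional event we use $N\le T$.

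Lemma 7(a) counts the clean intervals that are not straight. Altogether,
$$\varepsilon\,\mathbb E(N+1)\le C\varepsilon n+C\nu g+Cb^{-1/10}\sum_\ell\ell^{-3/2}G(\ell/2,12\ell),$$
where $\ell$ runs through a geometric sequence in $[d_1/12,2d_2]$.

We have $\varepsilon n\le\nu g=\Lambda^{1.27}n^{2/3}(\nu/n)^{2/3-0.27}$, which is summable over the bands. The last terms, summed over the bands, are at most $C\Lambda^{-1/10}\mathbb E\Gamma$. By (5.5),
$$\mathbb E\Gamma\le C\Lambda^{1.27}n^{2/3}+C\Lambda^{-1/10}\,\mathbb E\Gamma .$$
Since $\Gamma\le CT$ is bounded, the last term can be absorbed for large $\Lambda$. ∎

### 5.3 Lower bound on the force

**Proposition 9.** *Let $T\ge\Lambda^{100}$, and define $\ell_0$ by $\ell_0^{3/2}=\Lambda^{-1.3}n^{1/3}T$. Then*
$$A(x)\ge c\Lambda^{-3/4}n^{2/3}\qquad\text{for }\ \tfrac12T^{1/2}\le x\le\ell_0/10 .$$

*Proof. Step 1: the polymers meet before $T/2$.* Consider those $j\ge0$ for which $\ell_j=2^{-j}\ell_0\ge T^{1/3}$. Use (5.4) with $\nu=n$ and $b=2^j\Lambda$. Then $\theta=\theta(\ell_j)$ satisfies $\theta\ge2m$ and $b\le T/\theta\le b^3$. Cut $[0,T]$ into intervals of length $\theta$ and one remainder.

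A given interval is straight with probability at most $C/b$. Indeed, by (4.2), the polymer's positions at its two ends lie within $b\bar L(T)$ of zero, except with probability $Ce^{-cb^2}$. This leaves at most $Cb^8$ pairs of cells to which we apply Lemma 5.

An interval on which $D$ visits $[2\ell_j,4\ell_j]$ is either clean or contains a crossing of $[\ell_j,2\ell_j]$ or $[4\ell_j,6\ell_j]$. By (3.8), Lemma 7(a) and $G\le T$,
$$G(2\ell_j,4\ell_j)\le C\theta+CT/b+Cg\ell_j^{3/2}+Cb^{-1/10}T\le C\Lambda^{-0.03}2^{-j/10}T .$$
Distances below $4T^{1/3}$ contribute at most $16T^{2/3}$, by (3.7). Hence $G(0,\ell_0)\le T/100$ for large $\Lambda$. With (3.9),
$$\mathbb P(T_*>T/2)\le\frac{x}{\ell_0}+\frac{2G(0,\ell_0)}T\le\frac14 .$$

*Step 2: the approach is slow on a positive fraction of the scales.* We use Lemma 3(b), and Lemma 4 with
$$V_J=c\,\max_J|X-\mathrm{chord}|/\bar L(|J|).$$
This choice is allowed for small $c$, by Lemma 3(a) and monotonicity. Both lemmas also apply to $Y$, by tilt symmetry and $x\le\bar L(T)$. With probability at least $\frac12$, all their conclusions hold and $T_*\le T/2$. We work on this event.

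Lemma 3(b) and $x\ge\frac12T^{1/2}$ imply $T_*>T^{1/2}+1$. Let $t=\lfloor T_*\rfloor$. Going backwards from $t$, lay down consecutive intervals $J_0,\dots,J_q$ with $|J_j|=2^j$, where $q=\lfloor\frac12\log_2T\rfloor-1$. They form a chain.

Let $y_j\bar L(2^j)$ be the absolute displacement of $X$ over $J_j$, and index the $K_j$ in the same order. By (4.4),
$$y_j\le2^{-1/9}y_{j+1}+CK_j,\qquad y_q\le C\sqrt n .$$
Lemma 4 then gives $\sum_jy_j\le Cn$, and hence $\sum_j\operatorname{osc}_{J_j}X/\bar L(2^j)\le Cn$. The same holds for $Y$.

Now $D_t\le C\sqrt n\,\bar L(1)$, and $\max_{J_j}D$ is at most $D_t$ plus the oscillations of $X$ and $Y$ on $J_0,\dots,J_j$. Since $\bar L(2^j)$ grows geometrically,
$$\sum_{j\le q}\max_{J_j}D/\bar L(2^j)\le Cn .$$
Thus $0<D\le C\bar L(2^j)$ on $J_j$ for at least $q/2\ge cn$ values of $j$. Each of these intervals contributes at least
$$c\,2^j\bar L(2^j)^{-3/2}\ge c\Lambda^{-3/4}n^{-1/3}$$
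to $\Gamma$. The weight in (3.1) is at least $\frac12$ before $T/2$, so the claim follows. ∎

### 5.4 Proof of the theorem

Let $\Lambda_0$ be a sufficiently large constant. Fix an arbitrary horizon $T_1$ and define the finite number
$$\Lambda=\max\Big(\Lambda_0,\ \sup_{1\le s\le T_1}\frac{\sigma(s)}{s^{1/3}(1+\ln s)^{4/9}}\Big).$$
Then (U) holds for all $T\le T_1$.

*The lower trial bound.* We show that $\sigma(T)\ge\Lambda^{-1}T^{1/3}n^{4/9}$ for $1\le T\le T_1$. For $T\le\Lambda^{100}$ this follows from (4.3). For larger $T$, assume it up to $T/2$, which is (L). Then (3.1) and Proposition 9 give
$$C\sigma(T)^2\ge4\operatorname{Var}W\ge2\int_0^{\ell_0/10}A(x)\,dx\ge c\Lambda^{-1.62}\,T^{2/3}n^{8/9}. \tag{5.6}$$
Since $1.62<2$, this proves the bound at $T$. Induction over dyadic ranges of $T$ establishes (L) up to $T_1$.

*The upper trial bound.* Let $T\in[T_0,T_1]$ be regular. Apply Lemma 2(a) with $f(t)=x(1-t/T)$ and $x=K_0\sqrt{T\sigma(T)}$, so that $W^f=W_T(x,0)$. By (3.1), $A\le\mathbb E\Gamma$ and Proposition 8,
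$$c\,\sigma(T)^2\le C\Lambda^{1.27}n^{2/3}\sqrt{T\sigma(T)} .$$
Therefore
$$\sigma(T)\le C\Lambda^{0.85}\,T^{1/3}n^{4/9}. \tag{5.7}$$
This bound is trivial for $T\le T_0$. For general $T\le T_1$, choose a regular $\tau\le T$ with $\sigma(T)\le2\sigma(\tau)(T/\tau)^\eta$. Since $\eta<\frac13$, (5.7) at $\tau$ implies (5.7) at $T$, with twice the constant.

Thus $\Lambda\le\max(\Lambda_0,C\Lambda^{0.85})$, which forces $\Lambda=\Lambda_0$. As $T_1$ was arbitrary,
$$\sigma(T)\asymp T^{1/3}(1+\ln T)^{4/9}\qquad(T\ge1).$$

The tail bound and the upper variance bound now follow from (4.1). The lower variance bound follows from (5.6), and from (4.3) for bounded $T$. Every $T$ is regular with a fixed factor in place of 2, so Lemma 2(b) and (4.2) give the order of $\mathbb EX_{T/2}^2$. Finally, time reversal, (3.1) and Propositions 8 and 9 give the variance of height differences. ∎

## 6 Summary and discussion

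We have determined the scaling of the one-dimensional KPZ equation on the stability boundary $\rho=\frac14$ of [2,3].

a. The exponents $\chi=\frac12$ and $z=\frac32$ hold at every coupling, without any assumption on the existence of a fixed point.

b. The long-range noise nevertheless remains visible at all scales. However small $w>0$ is, the ratio $\operatorname{Var}h(t,0)/t^{2/3}$ diverges like $(\ln t)^{8/9}$. The logarithmic powers suggested by the one-loop flow are exact.

c. The mechanism is simple. The amplitude $A$ of the height correlations is the force accumulated by two polymers before they meet. They spend a time of order $\ell^{3/2}A^{-1/2}$ at distance $\ell$, where the force is $\ell^{-3/2}$. Each octave of distances therefore adds $A^{-1/2}$ to $A$, which gives $A^{3/2}\sim\ln\ell$. Propositions 8 and 9 are the rigorous form of this balance.

The proof uses the ordering of paths in one dimension and, in (3.5), the convexity of $R$ on the half-line. It treats droplet initial data, and it gives orders of magnitude rather than limiting amplitudes. It does not locate the stability boundary in higher dimensions. Since the long-range coupling flows to zero, we expect Tracy–Widom statistics on the scale $t^{1/3}(\ln t)^{4/9}$, but we have not proved this.

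## Appendix: Fluctuations at regular times

We prove Lemma 2. Write $\sigma=\sigma(T)$ and $\Omega=\Omega_T(\sigma)$, and take $T\ge T_0$ large. By (4.3) we may assume $\sigma\ge2$. In this appendix $m$ denotes a large integer independent of $T$.

*Step 1: $\mathbb E\Omega\ge c_1\sigma$.* Cut $[0,T]$ into $m$ slabs of length $s=T/m\ge1$, with free energies $W_{(i)}$. By regularity, $u:=2\sigma m^{-\eta}\ge\sigma(s)$. Define
$$U_i=\sup_{y,y'}\Big\{|W_{(i)}(y,y')-\mu_s|-\frac{y^2+y'^2}{8mT}\Big\},\qquad U=\sum_iU_i .$$
The $U_i$ are independent and nonnegative. Summing (4.1) over boxes of side $\sqrt{us}$ gives $\mathbb P(U_i>Ku)\le Cm^2e^{-K/2}$.

Let $B$ be a bridge between points $y,y'\in[-2L,2L]$, and put $V=\max B^2/(4T)$. Then $\ln Ee^{2V}\le C\sigma$, and
$$W_T(y,y')=\ln E\,e^{\Sigma},\qquad \Sigma=\sum_iW_{(i)}(B_{(i-1)s},B_{is}),\qquad|\Sigma-m\mu_s|\le U+V.$$
Hence $|W_T(y,y')-m\mu_s|\le U+C\sigma$ and $\Omega\le U+\mathbb EU+C\sigma$. Choosing $m$ so that $16u\le\sigma$ gives $\mathbb Ee^{4\Omega/\sigma}\le C$.

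The minimality of $\sigma$ gives $\mathbb Ee^{2\Omega/\sigma}>e$. By Cauchy–Schwarz, $\mathbb P(\Omega>\sigma/4)\ge c$, which proves the claim.

*Step 2: $\operatorname{Var}W\ge c_2\sigma^2$.* Now let $m$ be larger. Define $\hat W$ by replacing the first and last terms of $\Sigma$ by $\mu_s$. This changes the exponent by at most $U_1+U_m+2V/m$.

Under the bridge measure tilted by the modified exponent, the logarithm of the mean of $e^V$ is at most $2U+C\sigma$. Jensen's inequality therefore gives, on $[-2L,2L]^2$,
$$|W_T-\hat W|\le U_1+U_m+\tfrac2m(2U+C\sigma). \tag{A.1}$$
The right side has $L^2$ norm at most $Cu\ln m+C\sigma/m$. For any given $\epsilon>0$ this is below $\epsilon\sigma$ once $m$ is large.

The function $\hat W(y,y')+(y^2+y'^2)/2s$ is convex, being a logarithmic Laplace transform plus a convex quadratic. Its oscillation on $[-2L,2L]^2$ is at most $2U+Cm\sigma$. So $\hat W$ has Lipschitz constant at most $C(U+m\sigma)/L$ on $[-L,L]^2$.

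Passing to a finite grid and using stationarity, we get
$$\mathbb E\Omega\le C(m,\epsilon)\,\mathbb E|W-\mu_T|+3\epsilon\sigma .$$
The choice $\epsilon=c_1/6$ proves the claim.

*Step 3: decorrelation.* Choose a new, small $\epsilon$, and choose $m$ accordingly in (A.1). Let $r=KL$ with $K$ large. Let $R_2$ equal $R$ for $|x|\ge r$, continued by its tangent lines for $|x|<r$, and put $R_1=R-R_2$. Both are covariances by Pólya's criterion. So $\xi=\xi_1+\xi_2$ with independent parts, where $\xi_1$ has range $r$ and $R_2(0)\le Cr^{-1/2}$.

Let $\mathcal F$ be generated by $\xi_2$ and by the noise in the first and last slabs. The variable $\hat W(0,0)$ does not depend on those slabs. The Gaussian Poincaré inequality and (4.3) give
$$\operatorname{Var}\mathbb E[\hat W(0,0)\mid\mathcal F]\le TR_2(0)\le CK^{-1/2}\sigma^2 .$$
Together with (A.1), this yields $\|\mathbb E[W-\mu_T\mid\mathcal F]\|_2\le3\epsilon\sigma$ for large $K$.

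Restrict the partition function to paths with $\max|X|\le r$, subtract $\mu_T$ from its logarithm, and truncate the result at $\pm K\sigma$. By Lemma 3(a) and (4.1), the variable obtained is within $\epsilon\sigma$ of $W-\mu_T$ in $L^2$ when $K$ is large. Do the same for $W^f$.

If $K_0=3Km$, the two tubes are at least $r$ apart outside the first and last slabs. The two truncated variables are then independent given $\mathcal F$. Hence $|\operatorname{Cov}(W,W^f)|\le C\epsilon\sigma^2$. For small $\epsilon$, Step 2 now gives part (a).

*Step 4: wandering.* Let $f_y=y\min(t,T-t)/T$. By (2.3), $\partial_yW^{f_y}$ has the law of $\frac2TQ(X_{T/2})$. Part (a) therefore gives
$$c\sigma\le\frac{2K_0L}{T}\,\|X_{T/2}\|_2,$$
that is, $\|X_{T/2}\|_2\ge cL$.

For $T\le T_0$ the same bound holds, because $L\le C$ and the expectation of (2.3) gives $\mathbb E\operatorname{Var}_QX_{T/2}=T/4$. The Paley–Zygmund inequality and (4.2) now give part (b). The factor 2 in the definition of regularity affected only the values of the constants. ∎

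## References

1. M. Kardar, G. Parisi, Y.-C. Zhang, Phys. Rev. Lett. **56**, 889 (1986).
2. E. Medina, T. Hwa, M. Kardar, Y.-C. Zhang, Phys. Rev. A **39**, 3053 (1989).
3. H. K. Janssen, U. C. Täuber, E. Frey, Eur. Phys. J. B **9**, 491 (1999); arXiv:cond-mat/9808325.
4. E. Katzav, M. Schwartz, Phys. Rev. E **60**, 5677 (1999).
5. T. Kloss, L. Canet, B. Delamotte, N. Wschebor, Phys. Rev. E **89**, 022108 (2014).
6. M. Balázs, J. Quastel, T. Seppäläinen, J. Amer. Math. Soc. **24**, 683 (2011).
7. H. Lacoin, Ann. Probab. **39**, 139 (2011).
8. S. Bezerra, S. Tindel, F. Viens, Ann. Probab. **36**, 1642 (2008).
9. B. Dembin, D. Elboim, R. Peled, arXiv:2504.10379.
10. G. Ben Arous, P. Kivimae, arXiv:2605.05631.
11. L. Gerolla, M. Hairer, X.-M. Li, arXiv:2407.13215.
12. R. Basu, V. Sidoravicius, A. Sly, arXiv:2604.01214.
13. Y. Gu, J. Quastel, arXiv:2409.08465.
14. S. Karlin, J. McGregor, Pacific J. Math. **9**, 1141 (1959).
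15. C. M. Newman, A. L. Wright, Z. Wahrsch. Verw. Gebiete **59**, 361 (1982).
16. R. Basu, V. Sidoravicius, A. Sly, arXiv:2312.14143.
17. T. Hwa, D. S. Fisher, Phys. Rev. B **49**, 3136 (1994).
18. R. J. Adler, J. E. Taylor, *Random Fields and Geometry* (Springer, 2007), Theorems 1.3.3 and 2.1.1.
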